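\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\tree}{\mathcal{B}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{$\Z_2$--Thurston Norm and the Structure of Minimal Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the complexity of a closed hyperbolic 3--manifold exceeds twice the $\Z_2$--Thurston norm of a non-trivial class by $\delta$, then the manifold is shown to have a minimal triangulation that is layered outside of $O(\delta)$ tetrahedra. It follows that every one-cusped hyperbolic 3--manifold has infinite families of Dehn fillings along which complexity is exactly linear, with minimal triangulations obtained by layering.
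\end{abstract}

\maketitle

\section*{Prologue}

The complexity $c(M)$ of a closed, irreducible 3--manifold $M$ is the least number of tetrahedra from which it can be glued. With three exceptions, this is the invariant of Matveev \cite{Mat}. Any triangulation gives an upper bound, and the difficulty lies in the lower bounds. Jaco, Rubinstein and Tillmann \cite{JRT1,JRT2,JRT3} used $\Z_2$--cohomology to find lower bounds that are attained by infinite families. Their work was extended by Nakamura \cite{Nak} and by Jaco, Rubinstein, Spreer and Tillmann \cite{JRST1}, and Hobkirk and Spreer \cite{HS} recently used $\Z_3$--coefficients to treat the lens spaces $L(3n,1)$. In each case, minimality is known because a lower bound is met exactly, and the closed manifolds in question are Seifert fibred.

Less is known for hyperbolic manifolds. Lackenby and Purcell \cite{LP} determine the complexity of fibred ones up to a factor depending on the fibre. It is shown in \cite{JRST2} that the $\Z_2$--Thurston norm determines the complexity of suitable Dehn fillings up to an additive constant, and it is remarked there that exact values are not known for any infinite family of closed hyperbolic manifolds. A bounded gap does not identify minimal triangulations: the error might fluctuate, and the minimal triangulations of neighbouring fillings might be unrelated. What is needed is a description of the minimal triangulations that come close to the bound. Such a theory was proposed in \cite{JRT3}, with infinite families of minimal triangulations of hyperbolic manifolds as its aim.

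This paper gives such a description for hyperbolic manifolds, for one cohomology class and a gap of any size. It then produces infinite families of minimal triangulations from \emph{every} one-cusped hyperbolic manifold. The colouring of edges, the use of edge flips and the idea of charging edges of degree three to other edges are taken from \cite{JRT1,JRT3}. The compression of the canonical surface along even edges is taken from \cite{Nak}. The new ingredients are a count of the odd edges, which forces a linear structure on the triangulation, and an analysis of limits of minimal triangulations.

\section{Definitions, results and applications}

Let $M$ be a closed, orientable, hyperbolic 3--manifold and $0\neq\varphi\in H^1(M;\Z_2)$. For a closed surface $S$, let $\chi_-(S)$ be the sum of $\max\{0,-\chi(S_i)\}$ over its components $S_i$. The \emph{$\Z_2$--Thurston norm} $\norm{\varphi}$ is the least value of $\chi_-$ on embedded surfaces dual to $\varphi$. The \emph{defect} of $\varphi$ is
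$$\delta=c(M)-2\norm{\varphi}.$$
It is at least two \cite{JRT1,Nak}.

A \emph{band} is a sequence of tetrahedra, each layered on its predecessor along an annulus made up of two faces, in a pattern governed by $\varphi$. Up to identifications on its boundary, it is a piece of a layered solid torus or of a layered chain. The precise definition is in Section~\ref{sec:bands}.

\begin{theorem}[Structure]\label{thm:structure}
There is a universal constant $C$ with the following property. If $M$ is a closed, orientable, hyperbolic 3--manifold and $0\ne\varphi\in H^1(M;\Z_2)$ has defect $\delta$, then $M$ has a minimal triangulation consisting of at most $C\delta$ bands and at most $C\delta$ further tetrahedra.
\end{theorem}

In particular, the lower bounds coming from the norm and from the volume can be added.

\begin{corollary}\label{cor:volume}
There is a universal constant $C$ such that every $M$ as above is a Dehn filling of a manifold triangulated with at most $C\delta$ tetrahedra, and
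$$c(M)\ \ge\ 2\norm{\varphi}+\frac{\vol(M)}{C}.$$
\end{corollary}

Now let $X$ be a compact, orientable 3--manifold with boundary a torus and hyperbolic interior. By duality, there is $\varphi\in H^1(X;\Z_2)$ with non-trivial restriction to $\partial X$. A slope is \emph{even} if $\varphi$ vanishes on it, and \emph{odd} otherwise. Write $\Delta$ for the geometric intersection number of slopes, and $X(\alpha)$ for the Dehn filling along $\alpha$. A \emph{balanced ray} is a sequence of even slopes $\alpha_0,\alpha_1,\ldots$ with
$$\Delta(\alpha_{j-1},\alpha_{j})=2\quad\text{and}\quad\Delta(\alpha_{j-1},\alpha_{j+1})=4\qquad\text{for all } j\ge1.$$
Every even slope starts uncountably many balanced rays, since each step after the first can be made in two ways.

\begin{theorem}[Exact complexity along rays]\label{thm:filling}
For every $X$ as above and every balanced ray $(\alpha_j)$, there are integers $\kappa$ and $j_0$ such that
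$$c(X(\alpha_j))=2j+\kappa\qquad\text{for all } j\ge j_0.$$
Minimal triangulations of all these manifolds are obtained from a single minimal triangulation of $X(\alpha_{j_0})$, either by lengthening one band or by replacing one solid torus subcomplex with layered solid tori.
\end{theorem}

The even integers form a balanced ray on the exterior of a knot.

\begin{corollary}
For every hyperbolic knot $K\subset S^3$ there is an integer $\kappa$ such that $n$--surgery on $K$ has complexity exactly $n+\kappa$ for all sufficiently large even $n$.
\end{corollary}

Section~\ref{sec:colour} sets up the colouring, and Section~\ref{sec:even} shows that almost all even edges have the same neighbourhood. Theorem~\ref{thm:structure} and Corollary~\ref{cor:volume} are proved in Section~\ref{sec:bands}, and Theorem~\ref{thm:filling} in Section~\ref{sec:filling}.

The following questions are not settled here.

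(1) The proof of Theorem~\ref{thm:filling} gives the existence of $\kappa$ and $j_0$, but not their values. Can they be computed from a triangulation of $X$?

(2) Does the conclusion of Theorem~\ref{thm:structure} hold for every minimal triangulation, and for toroidal manifolds?

(3) Is there an analogue of Theorem~\ref{thm:structure} for the bound in \cite{JRT3}, which uses a subgroup of rank two?

(4) Is there an analogue of Theorem~\ref{thm:filling} for odd slopes, or for rays that are not balanced? The defect is then undefined or unbounded.

\section{Colourings of minimal triangulations}\label{sec:colour}

In Sections~\ref{sec:colour}--\ref{sec:bands}, $M$, $\varphi$ and $\delta$ are as in Theorem~\ref{thm:structure}, and $\tri$ is a minimal triangulation of $M$. The letter $C$ denotes universal constants.

\subsection{Layered solid tori}

An edge $e$ of degree $d(e)$ occurs $d(e)$ times as an edge of a tetrahedron. We call these occurrences the \emph{slots} of $e$. They are arranged cyclically around $e$, and consecutive slots are separated by a face.

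A \emph{layered solid torus} \cite{JR2} starts with one tetrahedron. Its edges meet the meridian disc $1$, $2$ and $3$ times (their \emph{weights}) and have degrees $3$, $2$ and $1$. Each further tetrahedron is layered on a boundary edge. It adds one to the degree of that edge, adds two to the degrees of the other two boundary edges, and creates a new edge of degree one. A layered solid torus with $n$ tetrahedra has $n-1$ interior edges, and each of its three boundary edges lies in both boundary faces. Let $L_2$ be the one obtained by layering once, on the edge of weight two. Its edge of weight one has degree five and lies in both tetrahedra.

A layered solid torus in $\tri$ is a subcomplex isomorphic to one of these. The following facts are proved in \cite{JR1} and \cite{JRT1}; see also \cite[Section 3.1]{JRT3} and \cite[Section 2]{Nak}.
\begin{itemize}
\item[(F1)] $\tri$ has one vertex, and every connected normal surface of positive Euler characteristic is the vertex link. All edges have degree at least three, and each edge of degree three is the interior edge of a copy of $L_2$.
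\item[(F2)] Distinct maximal layered solid tori in $\tri$ meet in at most one edge.
\item[(F3)] If a maximal layered solid torus with at least two tetrahedra has a boundary edge of degree four in $M$, then this edge lies in four distinct tetrahedra.
\end{itemize}
As there are no edges of degree two, a layered solid torus in $\tri$ never has a layer on its newest edge. So all its weights are positive, and only its edge of weight two can be an interior edge of degree three.

\subsection{The canonical surface}

A loop in $M$, and in particular an edge, is \emph{even} or \emph{odd} according to the value of $\varphi$ on it. The even edges of a tetrahedron are a pair of opposite edges (\emph{type 1}), the edges of one face (\emph{type 2}), or all six edges (\emph{type 3}). The \emph{canonical surface} $S$ has one quadrilateral in each tetrahedron of type 1 and one triangle in each tetrahedron of type 2. It meets each odd edge once and is dual to $\varphi$.

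Let $q,t,z$ be the numbers of tetrahedra of types 1, 2, 3, and let $g=-\chi(S)-\norm{\varphi}$. The next identity is from \cite{JRT1}.

\begin{lemma}\label{lem:identity}
We have $g\ge0$ and
$$t+\sum_{e\text{ even}}(d(e)-4)+4g=2\delta-4.$$
\end{lemma}

\begin{proof}
A normal surface meeting an edge exactly once has no vertex linking component, so $g\ge0$ by (F1). There are $|\tri|+1$ edges. If $E$ of them are even, then
$$\chi(S)=(|\tri|+1-E)-\tfrac12(4q+3t)+(q+t)=1-E+\tfrac12t+z.$$
The degrees of the even edges sum to $2q+3t+6z$. Hence $t+\sum(d(e)-4)=2|\tri|-4+4\chi(S)$.
\end{proof}

\subsection{Choice of triangulation}

From now on, $\tri$ has the fewest even edges among all minimal triangulations of $M$ and, subject to this, the most tetrahedra of type 2.

\begin{lemma}\label{lem:flip}
No even edge of degree four lies in four distinct tetrahedra, one of which is of type 1.
\end{lemma}

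\begin{proof}
The four tetrahedra would form an octahedron with the edge as its axis. Replacing the axis by either diagonal of the equator gives another minimal triangulation. Colour the vertices of the octahedron by $\Z_2$ so that the poles have colour $0$ and the odd edges are those joining different colours. Two adjacent vertices on the equator have colour $1$. If some diagonal is odd, the replacement lowers the number of even edges. Otherwise the whole equator has colour $1$. The replacement then keeps the number of even edges, and trades four tetrahedra of type 1 for four of type 2. Both cases contradict the choice of $\tri$.
\end{proof}

\section{The even edges}\label{sec:even}

\subsection{Charges}

Let $f$ be an edge of degree three. It is even, having weight two. By (F2), its copy of $L_2$ lies in a unique maximal layered solid torus $L(f)$, and distinct edges $f$ give distinct $L(f)$. We \emph{assign} $f$ to an even edge as follows.
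\begin{itemize}
\item If the core of $L(f)$ is even, assign $f$ to the edge of weight one.
\item If the core is odd, then all tetrahedra of $L(f)$ are of type 1 and exactly one of its boundary edges is even. Assign $f$ to this edge.
\end{itemize}
Let $m_0(e)$ and $m_1(e)$ count the edges assigned to $e$ by the first and the second rule. Define the \emph{charge} of an even edge $e$ to be $0$ if $d(e)=3$, and otherwise
$$\ch(e)=d(e)-4-m_0(e)-m_1(e).$$

\begin{lemma}\label{lem:charge}
Charges are non-negative, and
\begin{equation}\label{eq:charge}
t+\sum_{e\text{ even}}\ch(e)+4g=2\delta-4.
\end{equation}
If $\ch(e)>0$, then $d(e)\le6\ch(e)$. If $\ch(e)=0$, then $m_0(e)=0$, and either $d(e)\le4$ and $m_1(e)=0$, or $d(e)=5$ and $m_1(e)=1$.
\end{lemma}

\begin{proof}
We first show $m_1(e)\le1$. Otherwise two layered solid tori with odd cores meet precisely in $e$, which has weight at least two in each. A regular neighbourhood $N$ of their union is Seifert fibred over the disc with two exceptional fibres. The torus $\partial N$ is incompressible in $N$, so it compresses on the other side. Since $N$ contains an odd loop, it does not lie in a ball. Hence the other side is a solid torus, and $M$ is not hyperbolic.

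Next, suppose $m_1(e)=1$. Then $d(e)\neq3$ by (F1) and (F2), since $e$ is a boundary edge of a maximal layered solid torus. Also $d(e)\ne4$, by (F3) and Lemma~\ref{lem:flip}. So $d(e)\ge5$. This proves the claims about $e$ when $m_0(e)=0$.

Now suppose $m_0(e)\ge1$. Each copy of $L_2$ counted by $m_0(e)$ occupies five consecutive slots of $e$, and a solid torus counted by $m_1(e)$ occupies at least one. By (F2), each of these runs of slots is followed by a slot belonging to none of them. So $d(e)\ge6m_0(e)+2m_1(e)$, which gives $\ch(e)\ge d(e)/6$.

In particular, nothing is assigned to an edge of degree three. So \eqref{eq:charge} follows from Lemma~\ref{lem:identity}.
\end{proof}

\subsection{Regular edges}

An even edge $e$ is \emph{pure} if all tetrahedra containing it are of type 1. A \emph{hook} at $e$ is a tetrahedron of type 1 both of whose even edges are $e$. We call $e$ \emph{regular} if it is pure, has charge zero and degree four or five, and has exactly one hook. Even edges of degree at least four that are not regular are \emph{irregular}.

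\begin{lemma}\label{lem:regular}
We have $t+z\le C\delta$, and the degrees of the irregular edges sum to at most $C\delta$.
\end{lemma}

\begin{proof}
Call a tetrahedron \emph{bad} if it is of type 2 or contains an even edge of positive charge. By Lemma~\ref{lem:charge} there are at most $C\delta$ bad tetrahedra, and the degrees of the edges of positive charge sum to at most $12\delta$.

We claim that each tetrahedron $\sigma$ of type 3 is within distance five of a bad one in the dual graph. Suppose not. Tetrahedra of types 1 and 3 are never adjacent, so all tetrahedra within distance five are of type 3. Let $e$ be an edge of a tetrahedron $\sigma'$ within distance four of $\sigma$. It has charge zero. If $d(e)=3$, then $\sigma'$ lies in a copy of $L_2$ with even core, and so contains an edge of positive charge. If $d(e)=5$, then $e$ also lies in a tetrahedron of type 1, so $\sigma'$ is adjacent to one of type 2. Hence $d(e)=4$.

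The boundary of the 16--cell is a triangulated 3--sphere with all edges of degree four, and its dual graph has diameter four. Following the face pairings from $\sigma$ therefore defines a map from it to $\tri$ that respects adjacency. Its image is closed under adjacency, so all tetrahedra are of type 3. This contradicts $\varphi\ne0$. The claim follows, and so $z\le C\delta$.

It remains to count the irregular edges of charge zero, each of which has degree at most five. At most $6(t+z)$ of them are not pure.

A pure one without a hook has degree five, by Lemma~\ref{lem:flip}. Choose a set $B$ containing at least a sixth of these, no two in a common tetrahedron. In each tetrahedron containing an edge of $B$, replace the quadrilateral of $S$ by the two triangles at the ends of that edge. This gives a normal surface dual to $\varphi$, with Euler characteristic $\chi(S)+2|B|$. It meets each odd edge once, so by (F1) it has no component of positive Euler characteristic. Hence $2|B|\le g\le\delta$.

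Finally, suppose a pure edge $e$ of charge zero has two hooks. All faces of a hook contain $e$. So the hooks, together with the solid torus $L(f)$ of the edge assigned to $e$ if there is one, are closed under adjacency and make up all of $\tri$. There is therefore at most one such edge.
\end{proof}

\subsection{Counting the odd edges}

A regular edge is \emph{standard} if it has degree four and the two slots in its hook are not consecutive.

\begin{proposition}\label{prop:standard}
All but at most $C\delta$ tetrahedra are of type 1 and have both even edges standard.
\end{proposition}

\begin{proof}
Let $e$ be a regular edge of degree five, and $f$ the edge assigned to it. Let $K(e)\subseteq L(f)$ be the layered solid torus whose last layer creates $e$. It contains $f$ in its interior and occupies exactly one slot of $e$. The $K(e)$ have no tetrahedra in common. A regular edge interior to some $K(e)$ is standard, because it is created by one layer, survives the next and is covered by the third.

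Let $R$ be the set of regular edges not interior to any $K(e)$. Let $p$ of them have degree five, and let $p'$ of them have degree four without being standard. Apart from a possible slot in $K(e)$, each $e\in R$ has two slots in its hook and two other slots.

Form a graph $\Gamma$ with vertex set $R$ and one edge for each tetrahedron of type 1 whose even edges are two distinct members of $R$. Its components are paths and cycles. Let $D$ be the set of tetrahedra that are not in any $K(e)$, are not hooks at members of $R$, and are not edges of $\Gamma$. Each member of $D$ is of type 2 or 3, or contains an irregular edge, or contains an edge of degree three assigned to an irregular edge. So $|D|\le C\delta$ by Lemma~\ref{lem:regular}.

If $\Gamma$ has a cycle, the tetrahedra associated with that cycle are closed under adjacency, so $D$ is empty. In this case, move one edge of $\Gamma$ to $D$. Now $\Gamma$ is a union of paths. Each end of a path uses a slot in a tetrahedron of type 1 in $D$, so there are at most $|D|$ paths. If the $K(e)$ have $k$ tetrahedra in total, then
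\begin{equation}\label{eq:tets}
|\tri|\ \ge\ |D|+k+|R|+(|R|-|D|)=k+2|R|.
\end{equation}

Call an odd edge \emph{free} if it lies in no member of $D$ and is interior to no $K(e)$. We claim that there are at most $|R|-p'$ free edges.

Orient each path. The two remaining slots of $e\in R$ then lie in a preceding tetrahedron $y^-$ and a following tetrahedron $y^+$, which belong to $D$ at the ends of the path. Go around a free edge $o$, ignoring faces interior to the $K(e)$. Each face contains one even edge, and the even edges of consecutive faces are equal or adjacent in $\Gamma$. So they all lie on one path. Let $e$ be the last of them along this path, and say that $o$ \emph{ends} at $e$. Then $o$ is not an edge of $y^+$. It suffices to show that at most one free edge ends at $e$, and that none does if $e$ is counted by $p'$.

Let $x$ be the hook at $e$. The four slots in $x$, $y^-$ and $y^+$ are separated by four \emph{gaps}. A gap is a single face, or the pair of boundary faces of $K(e)$. Each gap carries two \emph{strands}: the two odd sides of the face, or the two odd boundary edges of $K(e)$. Going around $o$, one passes from strand to strand through the slots of $o$. Each odd edge of $x$ joins a gap next to the first slot of $e$ in $x$ to a gap next to the second, and each of the four combinations occurs once. The edge $o$ uses no gap next to $y^+$. There are two cases.

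Suppose the cyclic order is $y^-,x,y^+,x$. Every gap is next to $x$, so $o$ is an edge of $x$. It must be the unique one that joins the two gaps next to $y^-$.

Suppose the cyclic order is $y^-,y^+,x,x$, or its reverse. Let $G^-$, $G^+$ and $G$ be the gaps between $y^-$ and $x$, between $y^+$ and $x$, and between the two slots in $x$. The odd edges of $x$ join $G^-$ to $G^+$, $G^-$ to $G$, $G$ to $G^+$, and $G$ to itself. If the last of these joins the two different strands of $G$, then every strand of $G$ and $G^-$ leads to $G^+$, and no free edge ends at $e$. Otherwise it closes up one strand of $G$, and the other strands lead to $G^+$. So there is only one candidate for $o$. If $G$ is a single face, this candidate has degree one, contrary to (F1). This proves the claim.

The $K(e)$ have $k-p$ interior edges in total. Every other edge lies in a member of $D$, belongs to $R$, or is free. Hence
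$$|\tri|+1\ \le\ 6|D|+(k-p)+|R|+(|R|-p').$$
With \eqref{eq:tets}, this gives $p+p'\le6|D|\le C\delta$.

Each edge of degree three is assigned to an irregular edge or to one of the $p$ regular edges of degree five. So the degrees of all non-standard even edges sum to at most $C\delta$. Together with $t+z\le C\delta$, this proves the proposition.
\end{proof}

\section{Bands}\label{sec:bands}

\subsection{Straight bands and turns}

A \emph{band of length $r$} is a sequence of tetrahedra $x_1,y_1,x_2,\ldots,y_{r-1},x_r$, where the $x_i$ are the hooks at distinct standard edges $e_i$, and $y_i$ is of type 1 with even edges $e_i$ and $e_{i+1}$.

Let $x$ be the hook at a standard edge $e$. Label its vertices $a,b,c,d$ so that the oriented edges $ab$ and $cd$ both map to $e$. The permutation $(ac)(bd)$ is even and $M$ is orientable. So if a rotation about $e$ passes through $x$ from $abc$ to $abd$, it also passes through $x$ from $cda$ to $cdb$. Hence one neighbour of $x$ is glued to the faces $abc$ and $bcd$, and the other to $abd$ and $acd$.

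Each of these two pairs of faces forms an annulus with boundary edges $ac$ and $bd$, the \emph{hinges} of $x$. The interior edges of the annuli are $e,bc$ and $e,ad$ respectively. Thus $x$ is a layer on an annulus with two triangles, and it replaces one odd interior edge by another. Each neighbour of $x$ has a pair of opposite odd edges identified with $bc$ or $ad$, and is a layer on the same annulus which covers or creates $e$.

In a band, $y_i$ receives one such pair from $x_i$ and one from $x_{i+1}$. If the pairs differ, $y_i$ is a \emph{turn}. A band without turns is \emph{straight}.

A straight band is a layered chain in the sense of \cite{Bur}. All its tetrahedra have the same hinges, and each covers the older interior edge of the annulus. So each changes the triangulation of the annulus by a Dehn twist, always in the same direction. At a turn, both pairs of opposite odd edges are identified, and the annuli close up to tori. A band with turns is therefore layered on a torus with two triangles, following a path of flips that never backtracks. At each turn, the old hinge is covered and the newest odd edge becomes the hinge.

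\begin{lemma}\label{lem:bands}\
\begin{enumerate}
\item A straight band of length at least three contains an odd simple closed curve with meridian $\mu$ and a framing $f$, with the following property. Changing the length of the band by $s$, to any value at least three, gives a triangulation of the surgery on this curve with slope $\mu+2sf$.
\item Suppose a band has at least four turns. Between its second and its last but one turn, consecutive tetrahedra meet in embedded tori. These bound nested solid tori with odd cores.
\item Let $V$ denote the largest solid torus in (2). The solid tori $V$ of different bands are nested or have disjoint interiors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the core of an annulus in the middle of the band, framed by the annulus. It is homotopic to a hinge, and so is odd. Inserting two layers amounts to regluing the annulus by the square of a Dehn twist.

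(2) The three edges of such a torus are created and covered within the band. They are therefore distinct in $M$, and the torus is embedded. It contains an odd loop, so it does not lie in a ball. Being compressible, it bounds a solid torus, and the core of this is odd. The tori are parallel, so the solid tori are nested.

(3) Tori from different bands meet only at the vertex, and do not cross there. So the only other possibility is that the complement of one solid torus lies in the other. Then $\pi_1(M)$ would be cyclic.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:structure} and Corollary~\ref{cor:volume}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Form the graph whose vertices are the standard edges and whose edges are the tetrahedra of type 1 joining two distinct standard edges. Each vertex has degree at most two. A cycle would account for all of $\tri$, and in that case we omit one of its edges. The components are then paths, and each path gives a band. By Proposition~\ref{prop:standard}, at most $C\delta$ tetrahedra lie outside these bands. Each band ends at such a tetrahedron, so there are at most $C\delta$ bands.
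\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
Take the solid tori $V$ of all bands with at least four turns, and keep the maximal ones. Outside them, each band has at most three turns. Cut the bands at these turns. Replace each maximal $V$ by a solid torus with one tetrahedron, and shorten each longer straight band to length three.

The result is a triangulation of a closed manifold with at most $C\delta$ tetrahedra. By Lemma~\ref{lem:bands}, $M$ is obtained from it by surgery on the link formed by the cores of the new solid tori and one curve in each shortened band. The exterior of this link has a triangulation with at most $C\delta$ tetrahedra. Simplicial volume does not increase under Dehn filling \cite[Chapter 6]{Th}, so $\vol(M)\le C\delta$.
\end{proof}

\section{Dehn fillings}\label{sec:filling}

\subsection{Even slopes}

Consider a torus with a non-trivial $\Z_2$--cohomology class. Let $\tree$ be the graph whose vertices are the even slopes, two being joined if $\Delta=2$. We use the following results of Bredon and Wood \cite{BW} and Rubinstein \cite{Rub}.
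\begin{itemize}
\item $\tree$ is a tree. We write $\dist$ for its metric.
\item In a solid torus with even meridian $\gamma$, a connected surface bounded by one curve of slope $\beta$ has Euler characteristic at most $1-\dist(\beta,\gamma)$.
\item In a lens space whose two meridians are even and at distance $h\ge2$, the non-trivial class has norm $h-2$.
\end{itemize}

A triangulation $\theta$ of the torus with two triangles has exactly one even edge $e_\theta$. Flipping it gives a neighbour of $e_\theta$ in $\tree$, and we say that $\theta$ \emph{faces} this neighbour. Flipping either odd edge gives a triangulation facing another neighbour, at intersection number four from the first.

So a balanced ray is a geodesic in $\tree$ that can be followed with two flips per step. Suppose $\theta$ contains $\alpha_l$ and faces $\alpha_{l+1}$. Layer until the triangulation contains $\alpha_{j-1}$ and faces $\alpha_j$, and then fold along $\alpha_{j-1}$. For $j\ge l+3$, this gives a layered solid torus with boundary $\theta$, meridian $\alpha_j$ and
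\begin{equation}\label{eq:lst}
2(j-l)-2
\end{equation}
tetrahedra. The even edges of a band with turns likewise follow a geodesic in $\tree$.

For an odd slope $f$, the even slopes meeting $f$ once form a line $A_f\subset\tree$. The square of the Dehn twist about $f$ translates $\tree$ by one along $A_f$. Three consecutive vertices of $A_f$ determine $f$. Hence distinct lines of this kind share at most one edge, and a band has no turns while it follows $A_f$.

Having fixed $\theta$, write $\dist(\gamma)=\dist(e_\theta,\gamma)$, and let $|\gamma|$ be the least number of flips from $\theta$ to a triangulation containing $\gamma$. There is a triangulated solid torus with boundary $\theta$, meridian $\gamma$ and at most $|\gamma|+O(1)$ tetrahedra \cite{JR2}. Changing $\theta$ changes $\dist(\gamma)$ and $|\gamma|$ by bounded amounts. Along a balanced ray,
\begin{equation}\label{eq:ray}
\dist(\alpha_j)=j+O(1)\qquad\text{and}\qquad|\alpha_j|=2j+O(1).
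\end{equation}

\begin{lemma}\label{lem:solid}
A triangulated solid torus with boundary $\theta$ and even meridian $\gamma$ has at least $2\dist(\gamma)-2$ tetrahedra.
\end{lemma}

\begin{proof}
After at most one flip of an odd edge, $\theta$ faces a neighbour of $e_\theta$ that is not on the geodesic to $\gamma$. Continue from this neighbour along a balanced path, to a slope at distance three from $e_\theta$. By \eqref{eq:lst}, attaching at most five tetrahedra gives a lens space whose non-trivial class has norm $\dist(\gamma)+1$. Every triangulation of a lens space has at least $1+2\norm{\varphi}$ tetrahedra (\cite{JRT1}; see \cite[Theorem A]{Nak}). The lemma follows.
\end{proof}

From now on, $X$, $\varphi$ and $(\alpha_j)$ are as in Theorem~\ref{thm:filling}, and $M_j=X(\alpha_j)$. The class $\varphi$ extends to $M_j$, and $M_j$ is hyperbolic for large $j$. Bounds of the following kind are the subject of \cite{JRST2}.

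\begin{lemma}\label{lem:gap}
For large $j$, we have $2j-O(1)\le2\norm{\varphi}\le c(M_j)\le2j+O(1)$, where the norm is taken in $M_j$.
\end{lemma}

\begin{proof}
Fix a triangulation of $X$ with two boundary faces. Attaching layered solid tori gives the last inequality, and the middle one is $\delta\geq0$.

Only finitely many slopes bound normal surfaces in the triangulation of $X$ \cite{JS}. Normalise a surface realising $\norm{\varphi}$ in $M_j$. Surger it along its trivial curves on $\partial X$, and discard spheres. The resulting surface meets $\partial X$ in an odd number of curves of an even slope $\beta$ from a fixed finite set. For large $j$ we have $\beta\ne\alpha_j$, so no piece on either side of $\partial X$ has positive Euler characteristic. In the solid torus, join all but one of the boundary curves in adjacent pairs by annuli. This shows that $\norm{\varphi}\ge\dist(\beta,\alpha_j)-1=j-O(1)$.
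\end{proof}

\subsection{Limits of minimal triangulations}

By Lemma~\ref{lem:gap},
$$\kappa=\liminf_{j\to\infty}\,\big(c(M_j)-2j\big)$$
is an integer, and it is attained on an infinite set $J$ of large indices. We will repeatedly replace $J$ by an infinite subset. All limits and $O(1)$ terms refer to $j\in J$.

Let $\tri_j$ be a minimal triangulation of $M_j$ given by Theorem~\ref{thm:structure}. The defects are bounded. So we may assume that the number of bands is constant, and that the number of turns in each band is constant or tends to infinity. Take the solid tori $V$ of the bands of the second kind, and keep the maximal ones. Outside these, cut all bands at their turns. We may assume that the length of each resulting straight band is constant or tends to infinity.

The maximal solid tori $V$, and the straight bands outside them whose lengths tend to infinity, are called \emph{regions}. Only boundedly many tetrahedra lie outside the regions. Arguing as for Corollary~\ref{cor:volume}, we may assume that there is one compact manifold $Y$ from which every $M_j$ is obtained by attaching a solid torus with odd core for each region.

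A \emph{filling} is a sequence of solid tori $W_j\subset M_j$, bounded by a fixed torus of $Y$, each consisting of a fixed part of $Y$ and at least one of the attached solid tori. Its core is odd. Write $\gamma_j$ for its meridian, which is even, and $w_j$ for the number of tetrahedra in the regions it contains. Then $w_j\to\infty$.

Fix a triangulation $\theta$ of $\partial W_j$ with two triangles. The solid torus attached for a straight band with $w$ tetrahedra can be layered with $w+O(1)$ tetrahedra, by Lemma~\ref{lem:bands}(1). Combining this with fixed triangulations of the parts of $Y$, we find that $W_j$ and its complement have triangulations with boundary $\theta$ and with $w_j+O(1)$ and $|\tri_j|-w_j+O(1)$ tetrahedra respectively. Replacing $W_j$ by a layered solid torus cannot give fewer than $|\tri_j|$ tetrahedra. Hence
\begin{equation}\label{eq:minimal}
w_j\le|\gamma_j|+O(1).
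\end{equation}
In particular, $|\gamma_j|\to\infty$.

We distinguish two kinds of fillings.
\begin{itemize}
\item A filling is \emph{winding} if it is a single region $V$.
\item A filling is \emph{twisting about $f$}, where $f$ is an odd slope on $\partial W_j$, if one of its regions is a straight band with the following property. Changing the length of the band by $s$ replaces $W_j$ by a solid torus with meridian $\tau^s\gamma_j$. Here $\tau$ is the square of a left or right Dehn twist about $f$.
\end{itemize}
Each of the solid tori attached to $Y$ is of one of these kinds.

\begin{lemma}\label{lem:follow}
Consider a filling with $|\gamma_j|\le2\dist(\gamma_j)+O(1)$, and let $G_j$ be the geodesic in $\tree$ from $e_\theta$ to $\gamma_j$.
\begin{enumerate}
\item If the filling is winding, let $e_0=e_\theta,e_1,\ldots,e_r$ be the even edges of its band from $\partial V$ to the innermost torus of Lemma~\ref{lem:bands}(2). Then all but boundedly many of the last $e_i$ lie on $G_j$.
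\item If the filling is twisting about $f$, then $G_j$ runs along $A_f$, in the direction of $\tau$, for a length tending to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:minimal} and the hypothesis, $w_j\le2\dist(\gamma_j)+O(1)$.

(1) Apply Lemma~\ref{lem:solid} to the innermost solid torus. This gives $w_j\ge2r+2\dist(e_r,\gamma_j)-O(1)$. Hence
$$r+\dist(e_r,\gamma_j)-\dist(e_0,\gamma_j)=O(1).$$
Since $\tree$ is a tree, the left hand side is twice the distance from $e_r$ to $G_j$.

(2) Shorten the band to length three, that is, by some $s_j\to\infty$. The solid torus with meridian $\tau^{-s_j}\gamma_j$ then has a triangulation with boundary $\theta$ and $w_j-2s_j+O(1)$ tetrahedra. Lemma~\ref{lem:solid} gives
$$\dist(\tau^{-s_j}\gamma_j)\le\dist(\gamma_j)-s_j+O(1).$$
Identify $A_f$ with $\Z$ so that $\tau$ adds one and the vertex nearest to $e_\theta$ is $0$. Let $n_j$ be the vertex nearest to $\gamma_j$. The inequality says that $|n_j-s_j|\le|n_j|-s_j+O(1)$. So $n_j\ge s_j-O(1)$.
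\end{proof}

\begin{proposition}\label{prop:identify}
After passing to a subsequence, there is a winding or twisting filling whose complement is homeomorphic to $X$, by a fixed homeomorphism taking $\gamma_j$ to $\alpha_j$.
\end{proposition}

\begin{proof}
Consider a family of disjoint fillings, each winding or twisting, which together contain all regions. Let $Z$ be its complement. Initially $Z=Y$. No filling lies in a ball, since its core is odd, so $Z$ is irreducible. As $M_j$ is hyperbolic, $Z$ is not Seifert fibred. In particular, it is not a solid torus, and so its boundary is incompressible.

Suppose that $Z$ is not hyperbolic. Then its JSJ decomposition is non-trivial. All meridians tend to infinity. So for large $j$, the hyperbolic pieces remain hyperbolic after filling \cite{Th}, and the Seifert fibrations of the other pieces extend. Since $M_j$ is atoroidal, some Seifert piece $P$ becomes a solid torus. We may assume that $P$ does not depend on $j$. Let $f$ be its fibre.

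The filled piece fibres over a disc with at most one exceptional fibre, and $P$ is neither a solid torus nor the product of a torus and an interval. So one of the fillings attached to $P$ has meridian $\gamma_j$ meeting $f$ once, and we may assume that it is always the same one. Then $f$ is odd and $\gamma_j\in A_f$. It follows that $|\gamma_j|=2\dist(\gamma_j)+O(1)$, and that $G_j$ lies in $A_f$ apart from a bounded initial segment.

Now apply Lemma~\ref{lem:follow}. The filling is not winding, because its band would follow $A_f$ through unboundedly many turns. So it is twisting about a slope whose line has unbounded overlap with $A_f$, and this slope must be $f$.

The union of $P$ and the fillings attached to it is a new filling. Twisting along a vertical annulus in $P$ shows that it is again twisting about $f$. Replacing the fillings attached to $P$ by this one lowers the number of JSJ pieces of $Z$. So we may assume that $Z$ is hyperbolic.

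Now $M_j$ is obtained both from $Z$ and from $X$ by filling along slopes tending to infinity. By the hyperbolic Dehn surgery theorem \cite{Th}, there is $\varepsilon>0$ such that for large $j$, in either description, the cores are precisely the primitive closed geodesics shorter than $\varepsilon$. By Mostow rigidity, $Z$ has one boundary component, and there are homeomorphisms $Z\to X$ taking $\gamma_j$ to $\alpha_j$. They fall into finitely many homotopy classes, so we may take them to be independent of $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:filling}}

Take the filling given by Proposition~\ref{prop:identify}. By \eqref{eq:ray}, Lemma~\ref{lem:follow} applies to it. The geodesics $G_j$ follow the ray $(\alpha_l)$ from a fixed vertex onwards.

Suppose that the filling is twisting about $f$. By Lemma~\ref{lem:follow}(2), the ray eventually runs along $A_f$ in the direction of $\tau$. So $\tau\alpha_l=\alpha_{l+1}$ for large $l$. Fix a large $j_0\in J$. For $j\ge j_0$, lengthening the band in $\tri_{j_0}$ by $j-j_0$ gives a triangulation of $M_j$ with $|\tri_{j_0}|+2(j-j_0)=2j+\kappa$ tetrahedra.

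Suppose that the filling is winding. Fix a large $j_0\in J$. By Lemma~\ref{lem:follow}(1), the band in $\tri_{j_0}$ contains an embedded torus whose triangulation contains $\alpha_l$ and faces $\alpha_{l+1}$, for some $l\le j_0-3$. By Lemma~\ref{lem:solid}, the solid torus it bounds has at least $2(j_0-l)-2$ tetrahedra. For $j\ge j_0$, replace this solid torus by the layered solid torus \eqref{eq:lst} with meridian $\alpha_j$. This gives a triangulation of $M_j$ with at most $2j+\kappa$ tetrahedra.

In both cases, $c(M_j)\le2j+\kappa$ for all $j\ge j_0$. By the definition of $\kappa$, we also have $c(M_j)\ge2j+\kappa$ for all large $j$, and $j_0$ may be chosen in this range. So equality holds, and the triangulations just constructed are minimal.\qed

\end{document}
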